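\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{note}{Note}[section]

\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Bel}{\mathsf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title[Learning POMDPs without observability]{Learning Partially Observed MDPs without Observability: Almost Contracting Norms for Filters, Horizon Dependence and Average Cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

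\begin{abstract}
Known guarantees for learning a partially observed Markov decision process either grow exponentially with the horizon or need structure, typically that the measurements reveal the hidden state. We show that for time-invariant models neither is necessary. For every model with $K$ hidden states, $A$ actions and measurement set $\Y$, about $(KAH)^{O(K)}|\Y|\eps^{-2}$ episodes of uniformly random actions determine the $H$-stage cost of all history-dependent policies to within $\eps$. For such data, an exponent linear in $K$ is also necessary. The proof constructs a norm in which the filter update is almost a contraction, and which is polynomially equivalent to the distance seen in the data. We give three implications: (i) a bound for discounted costs, (ii) learning of average cost near-optimal policies from one trajectory at the parametric rate, under positive transitions and an arbitrary channel, and (iii) local H\"older continuity of the joint spectral radius with the sharp exponent.
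\end{abstract}

\maketitle

\section{Introduction}

We consider a partially observed Markov decision process (POMDP) whose dynamics are unknown. The hidden state space is $\X=\{1,\dots,K\}$ with $K\ge2$. The measurement set $\Y$ is finite, and the action set $\U$ has $A\ge2$ elements. A \emph{model} is a triple $\theta=(\mu,\T,Q)$ consisting of a prior, a transition kernel and a channel, and $\Theta_K$ is the set of all models. A \emph{policy} $\gamma=(\gamma_t)_{t\ge0}$ may be randomized and may use the whole observed past. The process evolves by $X_0\sim\mu$ and
\[
Y_t\sim Q(\cdot|X_t),\qquad U_t\sim\gamma_t(\cdot\,|Y_{[0,t]},U_{[0,t-1]}),\qquad X_{t+1}\sim\T(\cdot|X_t,U_t).
\]
For a known cost $c:\Y\times\U\to[0,1]$, the finite horizon and average cost criteria are
\[
J_H(\theta,\gamma)=\frac1H\,E_\theta^\gamma\Big[\sum_{t=0}^{H-1}c(Y_t,U_t)\Big],\qquad
J(\theta,\gamma)=\limsup_{H\to\infty}J_H(\theta,\gamma).
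\]
A state-dependent cost that is reported as a binary outcome fits this form after the last outcome is appended to the state and the measurement.

How much data is needed to evaluate policies, or to find a good one? Importance sampling needs a number of episodes exponential in $H$. This is unavoidable if the kernel varies with time or if there are about $H$ hidden states. Polynomial bounds have therefore been sought under observability conditions. This leaves a basic question: \emph{for a given number of hidden states and a time-invariant kernel, is the sample complexity polynomial in the horizon with no further assumption?} We prove that it is.

Our argument is related to an idea of Demirci, Kara and Y\"uksel \cite{DKY}. They show that, under a condition on $\T$ and $Q$, the filter update contracts a Wasserstein distance once it is averaged over the measurement. Value iteration then preserves a Lipschitz class, and the resulting bounds do not depend on the horizon. We also iterate a one-step bound summed over the measurement, but impose no condition on the model and choose the metric instead.

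\medskip
{\bf Contribution:}
\begin{itemize}
\item[(i)] Theorem \ref{main} bounds the distance between two models under any policy by their distance under random actions, times a polynomial in $H$. This gives a sample complexity polynomial in $H$, uniformly over $\Theta_K$. For uniformly random actions the optimal degree is of order $K$. The main tool is the construction of an almost contracting norm in Theorem \ref{norm}.
\item[(ii)] Section \ref{impl} derives three implications.
\begin{enumerate}
\item Subsection \ref{disc} treats discounted costs.
\item Subsection \ref{avg} shows that, for positive transitions and any channel, one trajectory of length about $\eps^{-2}$ yields an $\eps$-optimal average cost policy.
\item Subsection \ref{jsr} shows that the joint spectral radius of $N\times N$ matrices is locally H\"older continuous with exponent $1/N$.
\end{enumerate}
\end{itemize}

\subsection{Notation and preliminaries}

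We write $\|\cdot\|$ for the $\ell^1$ norm, which for probability measures is the total variation norm with range $[0,2]$. The letter $C$ denotes absolute constants.

{\bf Unnormalized filters.}
A \emph{word} of length $|w|=k$ is a sequence $w=(y_0,u_0,\dots,y_{k-1},u_{k-1})$. Define $K\times K$ matrices and word probabilities by
\[
L_{y,u}(x',x)=\T(x'|x,u)Q(y|x),\quad L_w=L_{y_{k-1},u_{k-1}}\cdots L_{y_0,u_0},\quad p_\theta(w)=\one^{\top}L_w\mu .
\]
The vector $L_w\mu$ is the unnormalized conditional law of $X_k$ given $w$. Under a policy $\gamma$, the first $k$ stages have law
\[
P_\theta^{\gamma,k}(w)=\gamma(w)p_\theta(w),
\]
where $\gamma(w)$ is the product of the probabilities that $\gamma$ assigns to the actions in $w$. For every $v\in\R^K$,
\begin{equation}\label{nonexp}
\sum_{y}\max_u\|L_{y,u}v\|\le\sum_y\sum_xQ(y|x)|v(x)|=\|v\|.
\end{equation}

{\bf A Bellman operator on seminorms.}
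Let $\mathcal L$ be a nonempty set of finite tuples $(L_i)_i$ of linear maps of a vector space. For a seminorm $g$ put
\begin{equation}\label{bell}
(\Bel g)(v)=\sup_{(L_i)\in\mathcal L}\ \sum_i g(L_iv).
\end{equation}
The operator $\Bel$ is monotone and positively homogeneous in $g$. For a POMDP we take the tuples $(L_{y,f(y)})_{y\in\Y}$ with $f:\Y\to\U$, so that $(\Bel g)(v)=\sum_y\max_ug(L_{y,u}v)$. Splitting off the first stage and using induction on $H$ gives, for every policy $\gamma$,
\begin{equation}\label{dp}
\sum_{|w|=H}\gamma(w)\,g(L_wv)\le(\Bel^Hg)(v).
\end{equation}

\subsection{The Learning Problem}

Data are collected by a logging policy $b$.

\begin{assumption}\label{overlap}
The policy $b$ is known, and after every history it gives every action probability at least $\kappa>0$.
\end{assumption}

Uniformly random actions satisfy this with $\kappa=1/A$. In an \emph{episode} the system starts from $\mu$, the policy $b$ is run for an independent number of stages that equals $k\ge1$ with probability $2^{-k}$, and the word is recorded. An episode thus lasts two stages on average, and its law is
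\[
P_\theta^b(w)=2^{-|w|}\,b(w)\,p_\theta(w),\qquad |w|\ge1 .
\]
The learner sees $n$ independent episodes. If the logs have a fixed length $H$, one can cut them at independent geometric times. This reproduces the protocol outside an event of probability at most $n2^{-H}$.

\subsection{Statement of the Main Result}

\begin{theorem}\label{main}
Let Assumption \ref{overlap} hold, let $H\ge1$, and put
\[
\Lambda=\big(12K^{3/2}H/\kappa\big)^{2K},\qquad d=K(1+KA+|\Y|).
\]
\begin{itemize}
\item[(i)] For all $\theta,\theta'\in\Theta_K$ and every policy $\gamma$,
\[
\|P_\theta^{\gamma,H}-P_{\theta'}^{\gamma,H}\|\le\Lambda\,\|P^b_\theta-P^b_{\theta'}\|.
\]
\item[(ii)] Let $\eps,\alpha\in(0,1)$ and
\[
n\ge C\,\frac{\Lambda^2}{\eps^2}\Big(d\log\frac{d\Lambda}{\eps}+\log\frac1\alpha\Big).
\]
There is an estimator $\hat\theta\in\Theta_K$ such that, for every $\theta\in\Theta_K$, with probability at least $1-\alpha$,
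\[
|J_H(\hat\theta,\gamma)-J_H(\theta,\gamma)|\le\eps/2\quad\text{for all policies $\gamma$ and all costs $c$.}
\]
On this event, a policy that is optimal for $\hat\theta$ is $\eps$-optimal for $\theta$.
\item[(iii)] Let $K\ge3$, $|\Y|\ge2$, $H\ge4(K-2)$, and let the logged actions be uniformly random. There are a cost and a policy $\gamma$ with the following property. Any estimator of $J_H(\theta,\gamma)$ that has error at most $1/3$ with probability at least $3/4$, for every $\theta\in\Theta_K$, needs
\[
n\ge\frac12\Big(\frac{(A-1)H}{4(K-2)}\Big)^{K-2}
\]
episodes, whatever their lengths.
\end{itemize}
\end{theorem}

The constants involve no property of $\T$ or $Q$. Suppose that $K\ge3$, $H\ge16K^2$ and $2\le|\Y|\le(AH)^K$. Then (ii) and (iii) show that evaluating policies to accuracy $1/3$ from uniformly random actions takes exactly $(AH)^{\Theta(K)}$ episodes.

\subsection{Examples}

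The first example compares the theorem with conditions on the channel.

\begin{example}
Let $K=2$, $\Y=\{0,1\}$, $Q(1|1)=\frac12+\sigma$ and $Q(1|2)=\frac12-\sigma$, with $\T$ arbitrary. The smallest singular value of $Q$ is $2|\sigma|$, so bounds expressed through it diverge as $\sigma\to0$. Theorem \ref{main} needs $A^9H^8\eps^{-2}$ episodes, up to constant and logarithmic factors, for all $\sigma$ at once.
\end{example}

The second example shows why the degree must grow with $K$.

\begin{example}\label{lock}
Let $k=K-2$ and $\tau=4k/H\le1$. The states are $1,\dots,k$, a goal $k+1$, and a trap. The goal and the trap are absorbing, and $X_0=1$. In a state $j\le k$, a distinguished action $u^*$ leads to $j+1$ with probability $\tau$ and otherwise leaves the state unchanged. Every other action leads to the trap. In the model $\theta_0$ the measurement is always $0$. In the model $\theta_1$ it is $1$ at the goal and $0$ elsewhere.

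Playing $u^*$ forever reaches the goal in mean time $k/\tau=H/4$. Uniformly random actions pass each state $j\le k$ with probability $\tau/(\tau+A-1)$. They ever reach the goal with probability at most $(\tau/(A-1))^k$.
\end{example}

\subsection{Literature Review and Comparison}

{\bf General models.}
Kearns, Mansour and Ng \cite{KMN} evaluate policies from random trajectories at a cost exponential in $H$. The guarantee of \cite{EKM}, which does not use resets, is also exponential in a horizon time. Krishnamurthy, Agarwal and Langford \cite{KAL} prove an exponential lower bound for every learner, using a lock whose correct action changes with time. Written as a time-invariant model, that lock has order $H$ states. It shows that a factor $A^{\Omega(K)}$ is necessary, but it does not force exponential growth in $H$ when $K$ is fixed. We know of no earlier upper bound polynomial in $H$ on all of $\Theta_K$.

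{\bf Observability conditions.}
Polynomial or quasi-polynomial bounds are known when the measurements reveal the state, in one or several steps \cite{JKKL,LCSJ,GMR}. The conditions in \cite{CBM,LNSJ} unify many such classes. For off-policy evaluation of history-dependent policies, Zhang and Jiang \cite{ZJ} obtain polynomial bounds under revealing conditions. All these bounds depend on a conditioning parameter that is unbounded on $\Theta_K$. They allow time-varying kernels and have a much better dependence on $K$, so they are preferable when that parameter is moderate.

The closest result without such a parameter is that of Kwon, Mannor, Caramanis and Efroni \cite{KMCE}. For latent MDPs, they obtain a bound polynomial in $H$ whose degree depends on the number of latent contexts. There the hidden variable stays constant during an episode. In Theorem \ref{main} it has arbitrary controlled dynamics.

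{\bf Average cost.}
The regret bounds of \cite{XCGZ,RMR} assume rank conditions on the model. Finite window Q-learning \cite{KY,DKY} needs only filter stability, but under exponential stability its state space has a size polynomial in $1/\eps$, with a degree that depends on the forgetting rate. Hu and Wager \cite{HW} study off-policy evaluation under mixing and overlap, with no bound on the number of hidden states. They show that the minimax rate is slower than the parametric one. Subsection \ref{avg} shows that, for positive transitions, a bound on the number of states restores the parametric rate up to logarithms.

{\bf Automata and matrix products.}
Two probabilistic automata that agree exactly on short words agree on all words \cite{Paz}. Theorem \ref{main}(i) is a stable form of this fact for adaptive policies. Discounted seminorms similar to \eqref{gdef} below appear in \cite{BGP}. Comparing norms through ellipsoids and rescaling coordinates are familiar devices in the study of the joint spectral radius \cite{Bochi,EW}, and we use both in Appendix \ref{appnorm}.

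\section{Proof of the Main Theorem}

By \eqref{nonexp}, the filter update does not expand the $\ell^1$ norm. But that norm cannot be estimated from data, since very different hidden vectors may produce almost the same measurements. The seminorm that the data do control can expand by a constant factor at each stage, which gives an exponential bound. The next result combines the useful properties of the two. Its proof is in Appendix \ref{appnorm}.

\begin{theorem}\label{norm}
Let $\Bel$ be as in \eqref{bell}, on a real or complex space of dimension at most $N$. Suppose that a norm $\nu$ and a seminorm $g$ satisfy
\[
\Bel\nu\le a\,\nu,\qquad \Bel g\le R\,g .
\]
Then for every $\eta\in(0,R]$ there is a seminorm $m$ such that
\[
\Bel m\le(a+\eta)\,m,\qquad g\le m\le N^{3/2}\big(2N^{3/2}R/\eta\big)^{N-1}g .
\]
\end{theorem}

The bound does not depend on how $\nu$ compares with $g$. This is the reason no observability parameter appears below. For $0<r\le1/(2A)$ define
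\[
\Delta_r(\theta,\theta')=\sum_{|w|\ge1}r^{|w|}\,|p_\theta(w)-p_{\theta'}(w)| .
\]

\begin{lemma}\label{key}
For all $\theta,\theta'\in\Theta_K$, all $H\ge1$ and every policy $\gamma$,
\[
\|P_\theta^{\gamma,H}-P_{\theta'}^{\gamma,H}\|\le\big(6K^{3/2}H/r\big)^{2K}\,\Delta_r(\theta,\theta').
\]
\end{lemma}

\begin{proof}
We run the two filters side by side. On $\R^K\times\R^K$ let $M_{y,u}=L_{y,u}\oplus L'_{y,u}$, where primes refer to $\theta'$, and let $\Bel$ be the operator of these maps. Put $v_0=(\mu,\mu')$ and $\phi(v,v')=\one^\top v-\one^\top v'$. Then
\[
\phi(M_wv_0)=p_\theta(w)-p_{\theta'}(w).
\]
Let $\nu$ be the $\ell^1$ norm. By \eqref{nonexp}, $\Bel\nu\le\nu$. Define
\begin{equation}\label{gdef}
g(v)=\sum_{|w|\ge0}r^{|w|}\,|\phi(M_wv)| .
\end{equation}
The series converges, because $\sum_{|w|=k}\nu(M_wv)\le A^k\nu(v)$ and $rA\le1/2$. Splitting off the first stage gives
\[
g(v)=|\phi(v)|+r\sum_{y,u}g(M_{y,u}v).
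\]
Hence $|\phi|\le g$ and $\Bel g\le g/r$. Also $g(v_0)=\Delta_r(\theta,\theta')$, since $\phi(v_0)=0$.

Apply Theorem \ref{norm} with $N=2K$, $a=1$, $R=1/r$ and $\eta=1/H$. We then iterate the Bellman operator, as is done for Lipschitz constants in \cite{DKY}. By \eqref{dp} and $|\phi|\le m$,
\begin{align*}
\|P_\theta^{\gamma,H}-P_{\theta'}^{\gamma,H}\|
&\le(\Bel^Hm)(v_0)\le(1+1/H)^H\,m(v_0)\\
&\le e\,(2K)^{3/2}\big(2(2K)^{3/2}H/r\big)^{2K-1}\Delta_r(\theta,\theta').
\end{align*}
Finally, $2\cdot2^{3/2}\le6$ and $e\,2^{3/2}\le6/r$.
\end{proof}

We also need to estimate the law of an episode. The minimum distance method of Yatracos \cite{Yat} does this; see Appendix \ref{appest}.

\begin{lemma}\label{est}
Let $\Theta\subset\Theta_K$ be nonempty and let $\xi,\alpha\in(0,1)$. If
\[
n\ge C\xi^{-2}\big(d\log(d/\xi)+\log(1/\alpha)\big),
\]
there is an estimator $\hat\theta\in\Theta$ such that, for every $\theta\in\Theta$, $\|P^b_{\hat\theta}-P^b_\theta\|\le\xi$ with probability at least $1-\alpha$.
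\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
(i) We have $b(w)\ge\kappa^{|w|}$ and $\kappa\le1/A$. Therefore $\Delta_{\kappa/2}(\theta,\theta')\le\|P_\theta^b-P^b_{\theta'}\|$, and Lemma \ref{key} applies with $r=\kappa/2$.

(ii) Use Lemma \ref{est} with $\Theta=\Theta_K$ and $\xi=\eps/\Lambda$. By (i), the $H$-stage laws of $\hat\theta$ and $\theta$ are within $\eps$ under every policy. The average of $H$ costs lies in $[0,1]$, so its two expectations differ by at most $\eps/2$. Applying this to the optimal policies of both models gives the last assertion.

(iii) In Example \ref{lock}, take $c(y,u)=1_{\{y=1\}}$ and let $\gamma$ always play $u^*$. Then $J_H(\theta_0,\gamma)=0$ and $J_H(\theta_1,\gamma)\ge1-\frac{H/4}{H}=\frac34$. An estimator as in the statement distinguishes the two models with both error probabilities at most $1/4$. The data under the two models can be coupled so that they coincide unless some episode reaches the goal. Hence $n(\tau/(A-1))^k\ge1/2$.
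\end{proof}

\section{Implications for Discounted Cost, Average Cost and Matrix Products}\label{impl}

We will use the following fact twice. If $k$ is geometric on $\{1,2,\dots\}$ with success probability $\delta$, then
\begin{equation}\label{geom}
E[k^j]\le E[k(k+1)\cdots(k+j-1)]=j!\,\delta^{-j}.
\end{equation}

\subsection{Discounted Cost}\label{disc}

For $\beta\in(0,1)$ let $J^\beta(\theta,\gamma)=(1-\beta)E^\gamma_\theta\sum_{t\ge0}\beta^tc(Y_t,U_t)$.

\begin{corollary}
Theorem \ref{main}(ii) holds for $J^\beta$ in place of $J_H$, with $H$ replaced by $2K/(1-\beta)$ in the definition of $\Lambda$.
\end{corollary}

\begin{proof}
The criterion $J^\beta$ is the expected cost of the last of $k$ stages, where $k$ is geometric with success probability $1-\beta$. By Theorem \ref{main}(i), \eqref{geom} and $(2K)!\le(2K)^{2K}$,
\[
|J^\beta(\theta,\gamma)-J^\beta(\theta',\gamma)|\le\frac12\Big(\frac{12K^{3/2}}{\kappa}\cdot\frac{2K}{1-\beta}\Big)^{2K}\|P_\theta^b-P^b_{\theta'}\| .
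\]
Now apply Lemma \ref{est}.
\end{proof}

\subsection{Average Cost from a Single Trajectory}\label{avg}

In this subsection the system cannot be reset, and the prior is arbitrary.

\begin{assumption}\label{pos}
For a known $\delta>0$, $\T(x'|x,u)\ge\delta$ for all $x,x',u$.
\end{assumption}

Note that $\delta\le1/K\le1/2$. No condition is placed on $Q$. Using Theorem \ref{main} with $H$ of order $1/\eps$ would cost $\eps^{-O(K)}$ samples. A uniform bound on relative value functions, the quantity at the center of \cite{DKY}, removes this loss.

\begin{theorem}\label{average}
Let Assumption \ref{pos} hold and let $\eps,\alpha\in(0,1)$. From one trajectory with uniformly random actions and of length
\[
(KA/\delta)^{CK}\,\frac{|\Y|}{\eps^2}\,\log^2\frac{2|\Y|}{\eps\alpha},
\]
one can construct a policy $\hat\gamma$ such that, with probability at least $1-\alpha$, the inequality $J(\theta,\hat\gamma)\le\inf_\gamma J(\theta,\gamma)+\eps$ holds for every prior.
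\end{theorem}

\begin{proof}
For a model satisfying Assumption \ref{pos}, let $\mu$ now denote the invariant law of the kernel $A^{-1}\sum_u\T(\cdot|\cdot,u)$. Its entries are at least $\delta$. Let $\theta,\theta'$ be two such models, each with its invariant law as prior, and put
\[
\Delta=\Delta_{1/(2A)}(\theta,\theta').
\]
For uniformly random actions, $\Delta=\|P^b_\theta-P^b_{\theta'}\|$.

\emph{Step 1: relative values.}
Bounds of the following kind are classical under positivity \cite{RS}; we need explicit constants. Let $V_t(z)$ be the least expected total cost of $t$ stages in $\theta$ when $X_0\sim z$, and let $a_t=\min_zV_t(z)$. The function $V_t$ is concave. After one stage the conditional law $z'$ of the state has entries at least $\delta$, so $z'\ge\delta\mu$ and
\[
V_t(z')\ge\delta V_t(\mu)+(1-\delta)a_t .
\]
By dynamic programming, $a_{t+1}\ge\delta V_t(\mu)+(1-\delta)a_t$. Since $a_{t+1}\le a_t+1$, we get
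\begin{equation}\label{Vmu}
V_t(\mu)\le a_t+\delta^{-1}.
\end{equation}

Let $z$ have entries at least $\delta$, and let $W_z(x)$ be the cost, from $X_0=x$, of a $t$-stage policy that is optimal for $z$. Then $W_z\ge a_t$ and $\sum_xz(x)W_z(x)=V_t(z)$. Hence $W_z\le a_t+(V_t(z)-a_t)/\delta$. Taking $z=\mu$ shows that $V_t\le a_t+\delta^{-2}$ everywhere. For every such $z$ it follows that
\begin{equation}\label{span}
a_t\le W_z(x)\le a_t+\delta^{-3}\qquad(x\in\X).
\end{equation}

Fix $H$, and let $\gamma^\theta$ be an optimal $H$-stage policy for $\theta$ that acts on the filter. After a measurement of probability zero, it takes any action and resets its filter to $\mu$. After any history, its continuation is then optimal for a prior with entries at least $\delta$, so \eqref{span} applies to it.

\emph{Step 2: excursions.}
Write $\T=\delta\mu+(1-\delta)\tilde\T$ and $\tilde\theta=(\mu,\tilde\T,Q)$. The model $\theta$ behaves like $\tilde\theta$, except that after each action an unobserved coin of bias $\delta$ may redraw the state from $\mu$. These restarts cut the trajectory into \emph{excursions}, whose lengths are independent and geometric. We define $\tilde\theta'$ in the same way.

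For functions on nonempty words, put
\[
(f*h)(w)=\sum_{w=w_1w_2}f(w_1)h(w_2),\qquad \|f\|_*=\sum_{|w|\ge1}(2A)^{-|w|}|f(w)|,
\]
where $w_1,w_2$ are nonempty. Then $\|f*h\|_*\le\|f\|_*\|h\|_*$. Let $p=p_\theta$ and $q(w)=(1-\delta)^{|w|-1}p_{\tilde\theta}(w)$, and define $p',q'$ likewise. We have $\|p\|_*=1$ and $\|q'\|_*\le1$. Conditioning on the first restart gives $p=q+\delta\,q*p$. Therefore
\[
q-q'=(p-p')-\delta\,(q-q')*p-\delta\,q'*(p-p'),
\]
and $\|q-q'\|_*\le\frac{1+\delta}{1-\delta}\Delta\le3\Delta$. With $r=(1-\delta)/(2A)\ge1/(4A)$, this yields $\Delta_r(\tilde\theta,\tilde\theta')\le3\Delta$. By Lemma \ref{key}, for every policy $\gamma$ and every $k$,
\begin{equation}\label{exc}
\|P^{\gamma,k}_{\tilde\theta}-P^{\gamma,k}_{\tilde\theta'}\|\le3\,(24K^{3/2}Ak)^{2K}\Delta .
\end{equation}

\emph{Step 3: replacing one excursion at a time.}
Continue $\gamma^{\theta'}$ arbitrarily after $H$ stages. Let $C_j$ be its expected total cost over $H$ stages when the first $j$ excursions are generated by $\tilde\theta$ and the later ones by $\tilde\theta'$. For $j\ge1$, we start the first excursion from an arbitrary prior $z$. Thus $C_0=V'_H(\mu')$, where $V'$ refers to $\theta'$, and $C_H$ is the cost of $\gamma^{\theta'}$ in $\theta$ from $z$.

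To compare $C_j$ and $C_{j+1}$, condition on the first $j$ excursions and on the length $k$ of the next one. In both systems, the expected remaining cost is the integral of the same function of that excursion's word. This function is the cost incurred during the excursion within the horizon, plus the cost in $\theta'$, from $\mu'$, of the continuation of $\gamma^{\theta'}$. By \eqref{span}, its oscillation is at most $k+\delta^{-3}\le2k\delta^{-3}$. Hence $|C_1-C_0|\le2\delta^{-4}$. For $j\ge1$, \eqref{exc} and \eqref{geom} give $|C_{j+1}-C_j|\le\Gamma\Delta$, where
\[
\Gamma=3\,(24K^{3/2}A)^{2K}(2K+1)!\;\delta^{-2K-4}\le(KA/\delta)^{CK}.
\]
Summing over $j$,
\[
C_H\le V_H'(\mu')+2\delta^{-4}+H\Gamma\Delta .
\]
Exchanging the two models gives $V'_H(\mu')\le V_H(\mu)+2\delta^{-4}+H\Gamma\Delta$. Together with \eqref{Vmu}, this shows that $C_H\le a_H+5\delta^{-4}+2H\Gamma\Delta$ for every $z$.

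Any policy pays at least $a_H$ in expectation on each block of $H$ stages, so $\inf_\gamma J(\theta,\gamma)\ge a_H/H$ for every prior. The policy $\hat\gamma$ that starts $\gamma^{\theta'}$ afresh every $H$ stages therefore satisfies
\begin{equation}\label{final}
J(\theta,\hat\gamma)\le\inf_\gamma J(\theta,\gamma)+5\delta^{-4}/H+2\Gamma\Delta .
\end{equation}

\emph{Step 4: estimation.}
Let $\Theta$ consist of the models that satisfy Assumption \ref{pos} and have their invariant law as prior. Let $n$ be the sample size in Lemma \ref{est} for accuracy $\xi=\eps/(4\Gamma)$ and level $\alpha/2$. Put $\ell=\lceil\delta^{-1}\log(4n/\alpha)\rceil$.

Divide a trajectory of length $2\ell n$ into $n$ equal segments. Discard the first $\ell$ stages of each, and cut the remainder at an independent geometric time of mean $2$. Given the earlier segments, the state after the discarded stages can be coupled with a draw from $\mu$, with failure probability at most $(1-\delta)^\ell$. The geometric time exceeds $\ell$ with probability $2^{-\ell}\le(1-\delta)^\ell$. So the resulting words coincide with $n$ independent episodes outside an event of probability $2n(1-\delta)^\ell\le\alpha/2$.

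Take $\theta'=\hat\theta$ and $H=\lceil10\delta^{-4}/\eps\rceil$ in \eqref{final}. The length $2\ell n$ is within the stated bound.
\end{proof}

\begin{note}
The same data evaluate memoryless stationary policies, the kind considered in \cite{HW}. Under such a policy the hidden chain has transition probabilities at least $\delta$. Its average cost is therefore within $(1-\delta)^t$ of the expected cost at stage $t$. Apply Lemma \ref{key} with $H=1+\lceil\delta^{-1}\log(1/\eps)\rceil$, and estimate the model as in Step 4. For fixed $K,A,\Y,\delta,\alpha$, all these average costs are determined to within $O(\eps)$ by $\eps^{-2}\operatorname{polylog}(1/\eps)$ stages.
\end{note}

\subsection{The Joint Spectral Radius}\label{jsr}

Theorem \ref{norm} also applies when each tuple consists of a single matrix. The joint spectral radius \cite{RotaStrang} of a nonempty compact set $\mathcal A$ of real or complex $N\times N$ matrices is
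\[
\rho(\mathcal A)=\lim_{k\to\infty}\ \max_{M_i\in\mathcal A}\|M_k\cdots M_1\|_2^{1/k},
\]
where $\|\cdot\|_2$ is the Euclidean operator norm. Wirth \cite{Wirth} proved that $\rho$ is locally Lipschitz on irreducible sets. Epperlein and Wirth \cite{EW} proved pointwise H\"older continuity, and local H\"older continuity for $N=2$ where $\rho>0$. They left local H\"older continuity in general open.

\begin{corollary}
Suppose that all matrices in $\mathcal A$ and $\mathcal A'$ have norm at most $R$, and that the two sets are at Hausdorff distance $\eps$. Then
\[
|\rho(\mathcal A)-\rho(\mathcal A')|\le3N^{3/2}R^{1-1/N}\eps^{1/N}.
\]
\end{corollary}

\begin{proof}
Assume $\eps>0$ and put $\eta=2N^{3/2}R^{1-1/N}\eps^{1/N}$. If $\eta>R$ the claim is trivial, since both radii lie in $[0,R]$. Otherwise let $a>\rho(\mathcal A)$, let $g$ be the Euclidean norm, and put
\[
\nu(v)=\sup_{k\ge0}\ \max_{M_i\in\mathcal A}a^{-k}g(M_k\cdots M_1v).
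\]
For the operator $\Bel$ of $\mathcal A$ we have $\Bel\nu\le a\nu$ and $\Bel g\le Rg$. Let $m$ be the norm given by Theorem \ref{norm}. For $M'\in\mathcal A'$ choose $M\in\mathcal A$ within distance $\eps$. Then
\begin{align*}
m(M'v)&\le m(Mv)+m((M'-M)v)\\
&\le\Big(a+\eta+\eps N^{3/2}(2N^{3/2}R/\eta)^{N-1}\Big)m(v)=\Big(a+\frac32\eta\Big)m(v).
\end{align*}
Hence $\rho(\mathcal A')\le a+\frac32\eta$. Let $a\downarrow\rho(\mathcal A)$ and use symmetry.
\end{proof}

The exponent $1/N$ is optimal, as a nilpotent Jordan block with $\eps$ added in the corner shows.

\section{Concluding Remarks}

For a fixed number of hidden states, a time-invariant POMDP can be learned from a number of samples polynomial in the horizon, with no observability condition. The argument replaces an assumed contraction of the filter by a norm built for the pair of models being compared.

The results concern sample size only: the estimator searches a net of models and is not computationally efficient. For uniformly random actions, the optimal degree in $H$ lies between $K-2$ and $4K$, and we do not determine it exactly. The upper bound also serves a learner who chooses its own actions, but Theorem \ref{main}(iii) does not apply to such a learner. Whether adaptive exploration can make the degree independent of $K$ remains open.

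\appendix

\section{Proof of Theorem \ref{norm}}\label{appnorm}

We diagonalize the two norms simultaneously and shorten every large gap between their scales. At a large gap the maps are nearly block triangular, so shortening it costs little.

\begin{proof}
\emph{Reduction to a norm.}
The kernel of $g$ is invariant under all the maps, because $\Bel g\le Rg$. The maps thus act on the quotient space, where $g$ is a norm. The quotient norm of $\nu$ still satisfies $\Bel\nu\le a\nu$, since for $z$ in the kernel,
\[
\sum_i\nu(L_iv+L_iz)\le a\,\nu(v+z)
\]
and each $L_iz$ lies in the kernel. If the quotient is trivial, take $m=0$. The claimed bound increases with $N$. We may therefore assume that $g$ is a norm and that the dimension is exactly $N$.

\emph{Coordinates.}
By John's theorem, every norm on an $N$-dimensional real or complex space lies between some inner product norm and $\sqrt N$ times that norm \cite{John,TJ}. Apply this to $g$ and to $\nu$, and diagonalize the two inner products simultaneously. We obtain a basis $e_1,\dots,e_N$, with Euclidean norm $|\cdot|$, and a matrix $D=\operatorname{diag}(t_1,\dots,t_N)$ with $t_1\ge\dots\ge t_N>0$, such that
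\begin{equation}\label{john}
|v|\le g(v)\le\sqrt N\,|v|,\qquad |Dv|\le\nu(v)\le\sqrt N\,|Dv| .
\end{equation}
Let $G=2N^{3/2}R/\eta>1$, and define
\[
t'_N=1,\qquad t'_j=t'_{j+1}\min\{t_j/t_{j+1},\,G\},\qquad s_j=t'_j/t_j .
\]
Put $D'=\operatorname{diag}(t'_1,\dots,t'_N)$ and
\[
I=\{j<N:\ t_j>Gt_{j+1}\}\cup\{N\}.
\]
Then $G^{N-1}\ge t'_1\ge\dots\ge t'_N=1$. The sequence $(s_j)$ is nondecreasing, and $s_j=s_{j+1}$ for $j\notin I$.

\emph{The new norm.}
Let $F_j=\operatorname{span}(e_1,\dots,e_j)$ and
\[
m_0(v)=\inf\Big\{\sum_{j\in I}s_j\,\nu(z_j):\ v=\sum_{j\in I}z_j,\ z_j\in F_j\Big\}.
\]
This is a seminorm. For $z\in F_j$ we have $|D'z|\le s_j|Dz|\le s_j\nu(z)$, so $m_0(v)\ge|D'v|$. Given $l$, let $j$ be the first element of $I$ with $j\ge l$. Then $e_l\in F_j$ and $s_j=s_l$, so $m_0(e_l)\le s_l\nu(e_l)\le\sqrt N\,t'_l$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{equiv}
|D'v|\le m_0(v)\le N\,|D'v| .
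\end{equation}
By \eqref{john} and \eqref{equiv}, the norm $m=\sqrt N\,m_0$ satisfies $g\le m\le N^{3/2}G^{N-1}g$.

\emph{Almost contraction.}
Fix $(L_i)\in\mathcal L$, $j\in I$ and $z\in F_j$. We claim that
\begin{equation}\label{claim}
\sum_im_0(L_iz)\le(a+\eta)\,s_j\,\nu(z).
\end{equation}
For $j=N$ this follows from $m_0\le s_N\nu$ and $\Bel\nu\le a\nu$. Let $j<N$, and let $w_i$ be the part of $L_iz$ in the coordinates $j+1,\dots,N$. Since $L_iz-w_i\in F_j$,
\begin{equation}\label{split}
m_0(L_iz)\le s_j\nu(L_iz-w_i)+m_0(w_i)\le s_j\nu(L_iz)+s_j\nu(w_i)+m_0(w_i).
\end{equation}
As $j\in I$, we have $t_{j+1}<t_j/G$ and $t'_{j+1}=t'_j/G$. By \eqref{john} and \eqref{equiv},
\[
s_j\nu(w_i)+m_0(w_i)\le\big(\sqrt N\,s_jt_{j+1}+Nt'_{j+1}\big)|w_i|\le\frac{2Nt'_j}{G}\,|w_i| .
\]
Moreover $|z|\le|Dz|/t_j\le\nu(z)/t_j$, because $z\in F_j$. Hence
\[
\sum_i|w_i|\le\sum_ig(L_iz)\le R\,g(z)\le R\sqrt N\,\nu(z)/t_j .
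\]
Summing \eqref{split} over $i$ now gives
\[
\sum_im_0(L_iz)\le\Big(a+\frac{2N^{3/2}R}{G}\Big)s_j\,\nu(z),
\]
which is \eqref{claim}. For a general $v$, apply \eqref{claim} to each term of a decomposition $v=\sum_{j\in I}z_j$, and take the infimum over decompositions. This yields $\Bel m_0\le(a+\eta)m_0$, and the same holds for $m$.
\end{proof}

\section{Proof of Lemma \ref{est}}\label{appest}

\begin{proof}
A model is a point of $[0,1]^d$. Divide this cube into cells of side at most $\zeta=\xi/(18(K+|\Y|))$, and choose one element of $\Theta$ in every cell that meets $\Theta$. This gives $M\le(1+1/\zeta)^d$ candidates, with episode laws $P_1,\dots,P_M$.

Write $P=P_\theta^b$, and let $i^*$ be the candidate in the cell of $\theta$. Replace the prior and then the kernels of $\theta$ one stage at a time. Since an episode has mean length $2$,
\[
\|P_{i^*}-P\|\le K\zeta+2(K+|\Y|)\zeta\le\xi/6 .
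\]

Let $\hat P$ be the empirical law of the episodes, and put $S_{jk}=\{w:P_j(w)>P_k(w)\}$. The estimator is a candidate $\hat\imath$ that minimizes the score
\[
\max_{j,k}|P_i(S_{jk})-\hat P(S_{jk})|
\]
over $i$. By Hoeffding's inequality, $|\hat P(S_{jk})-P(S_{jk})|\le\xi/8$ for all $j,k$, except with probability $2M^2e^{-n\xi^2/32}$. This is at most $\alpha$ for the stated $n$.

On the remaining event the score of $i^*$ is at most $\xi/12+\xi/8$, and so is the score of $\hat\imath$. Thus
\[
\|P_{\hat\imath}-P_{i^*}\|=2\,\big|P_{\hat\imath}(S_{\hat\imath i^*})-P_{i^*}(S_{\hat\imath i^*})\big|\le4\Big(\frac{\xi}{12}+\frac\xi8\Big)=\frac{5\xi}6 ,
\]
and $\|P_{\hat\imath}-P\|\le\xi$.
\end{proof}

\end{document}
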